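\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\def\Div{\mathrm{div}}
\def\R{\mathbb{R}}
\def\loc{\mathrm{loc}}

\begin{document}

\title[The $C^{p'}$ conjecture in a dimension-free range]{The $C^{p'}$ regularity conjecture for equations and systems in a dimension-free range of exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that solutions of the $p$-Poisson equation with bounded source are locally $C^{1,\frac1{p-1}}$, in every dimension, when $2<p\le 2.3$. For $2<p\le 2.2$ the same holds for the $p$-Poisson system, with any number of components. In the scalar range, $\frac1{p-1}$ is consequently the optimal spatial H\"older exponent of the gradient of $p$-caloric functions. The proof rests on a monotonicity formula for the Hermite expansion of the rescaled solution.

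\bigskip
\noindent\textbf{AMS Subject Classifications MSC 2020:} 35B65, 35J47, 35J92, 35K92.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s1}

This paper concerns the optimal interior regularity of weak solutions $u:B_1\subset\R^n\to\R^N$ of
\begin{equation}\label{1.1}
-\Div(|Du|^{p-2}Du)=f,
\end{equation}
where $p>2$, $n\ge2$ and $N\ge1$, and of scalar solutions of the evolution equation
\begin{equation}\label{1.2}
u_t-\Div(|Du|^{p-2}Du)=0.
\end{equation}
With $p'=\frac p{p-1}$, the function $|x|^{p'}$ solves \eqref{1.1} with a constant source. The \textit{$C^{p'}$ conjecture} states that nothing worse can happen: if $N=1$ and $f$ is bounded, then $u\in C^{1,\frac1{p-1}}_{\loc}$.

H\"older continuity of the gradient is classical (see \cite{Ur68,Uh77,D83,T84,DF85}), but the classical exponent is small and implicit. For this reason, sharp estimates usually contain the unknown optimal exponent $\alpha_{\mathrm H}$ of the corresponding homogeneous equation. This is the case in \cite{AZ} for \eqref{1.1}. It is also the case in the work of Amaral, da Silva, Ricarte and Teymurazyan \cite{ASRT} on \eqref{1.2} with a source in $L^{q,r}$, which was our starting point. What such results leave open is the size of $\alpha_{\mathrm H}$.

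Ara\'ujo, Teixeira and Urbano proved the conjecture in the plane \cite{ATU17}. In \cite{ATU18} they reduced it, in any dimension, to a $C^{1,\alpha}$ estimate for $p$-harmonic functions with $\alpha>\frac1{p-1}$; the two statements are in fact equivalent \cite{MWZ2}. For $n\ge3$, Lee and Lee \cite{LL} proved the conjecture when $2<p<2+\varepsilon_n$, and Oh \cite{Oh1} showed that in a range of this form the planar exponent of \cite{IM89} is the optimal homogeneous one. Ma, Wang and Zhu \cite{MWZ1} treated $p\ge p_0(n)$, and Oh \cite{Oh2} treated axially symmetric solutions. All these results are scalar, and their thresholds depend on the dimension.

Here we prove the conjecture for a fixed interval of exponents in all dimensions at once, and we extend it to systems. Our standing assumption is
\begin{equation}\label{cc}\tag{P}
2<p\le\frac{23}{10}\quad\text{if }N=1,\qquad\qquad 2<p\le\frac{11}{5}\quad\text{if }N\ge2.
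\end{equation}
We show (Theorem \ref{t4.1}) that $p$-harmonic maps are of class $C^{1,\alpha}$ for every $\alpha$ below
\begin{equation}\label{1.3}
\alpha_*:=1-\sigma(p-2),\qquad
\sigma:=\begin{cases}3/4&\text{if }N=1,\\ 41/50&\text{if }N\ge2.\end{cases}
\end{equation}
Under \eqref{cc} one has $\sigma<\frac1{p-1}$, which is the same as $\alpha_*>\frac1{p-1}$. We deduce that for $f\in L^q$, $n<q\le\infty$, solutions of \eqref{1.1} are $C^{1,\alpha}$ with the optimal exponent
\begin{equation}\label{1.4}
\alpha=\frac1{p-1}\Big(1-\frac nq\Big).
\end{equation}
Together with the bound on $u_t$ of Lee, Lian, Yun and Zhang \cite{LLYZ}, this identifies the optimal spatial exponent for \eqref{1.2} as $\frac1{p-1}$ (Corollary \ref{c4.1}). For systems we know of no earlier proof of the $C^{p'}$ estimate for any $p>2$; it would follow from a stronger conjecture of Balci, Diening and Weimar \cite[Conjecture 2.28]{BDW}. The following table lists where the estimate holds for general solutions.

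\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
Dimension & Components & Exponents & Reference\\ \hline
$n=2$ & $N=1$ & $p>2$ & \cite{ATU17}\\ \hline
$n\ge3$ & $N=1$ & $2<p<2+\varepsilon_n$ & \cite{LL}\\ \hline
$n\ge3$ & $N=1$ & $p\ge p_0(n)$ & \cite{MWZ1}\\ \hline
every $n$ & $N=1$ & $2<p\le2.3$ & Theorem \ref{t4.1}\\ \hline
every $n$ & every $N$ & $2<p\le2.2$ & Theorem \ref{t4.1}\\ \hline
\end{tabular}
\end{center}

We do not settle the conjecture for all $p$. The endpoints in \eqref{cc} come from the method, and we have no reason to think they are optimal.

The proof expands $u(rx)$ in Hermite polynomials and follows the modes as $r$ varies. Treating the nonlinear term as a perturbation of the Laplacian, in the manner of Cordes \cite{C56}, gives the exponent $1-\sqrt2\,(p-2)$, which is below $\frac1{p-1}$. The loss occurs on the quadratic mode. The decisive role of this mode is taken from \cite{LL}, and its evolution in $r$, measured by the spread of its eigenvalues, appears in \cite{Oh1}. The new ingredient is an exact integration by parts against a function of the \textit{direction} of the gradient (Lemma \ref{l3.1}). It holds for any map, whether or not it is close to a quadratic. Combined with two pointwise inequalities, it bounds the nonlinear term by an expression that is diagonal in the Hermite modes and involves neither $n$ nor, for systems, $N$. This gives a monotonicity formula and the growth estimate at critical points. The passage to all points, by separating the critical zone from its complement, follows \cite{ATU17,ATU18,ASRT}.

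Section \ref{s2} collects known estimates and the pointwise inequalities. Section \ref{s3} contains the monotonicity formula. The main theorem and its consequences are in Section \ref{s4}.

\section{Preliminaries}\label{s2}

We write $\kappa:=p-2$. Matrices and tensors carry the Euclidean norm, and $X:Y$ is the scalar product of two matrices. The constants $C$ may depend on $n$, $N$, $p$, $q$ and on the exponent $\alpha$ under consideration.

\begin{definition}
A map $u\in W^{1,p}_{\loc}(B_1;\R^N)$ is a weak solution of \eqref{1.1} if
$$
\int_{B_1}|Du|^{p-2}Du:D\varphi\,dx=\int_{B_1}f\cdot\varphi\,dx
\qquad\text{for all }\varphi\in C_c^\infty(B_1;\R^N).
$$
When $f=0$ we call it $p$-harmonic.
\end{definition}

We use the following known estimates. For $f=0$ they go back to \cite{Uh77}; the usual interpolation argument lowers the exponent on the right of \eqref{2.2} from $p$ to $2$. For $f\in L^q$, write $f$ as the divergence of a H\"older continuous field and apply the Campanato estimates of \cite{DKS} together with Caccioppoli's inequality.

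\begin{proposition}\label{p2.1}
Let $p>2$ and $n<q\le\infty$. There is $\alpha_0=\alpha_0(n,N,p,q)>0$ such that every bounded weak solution of \eqref{1.1} satisfies, for $R<1$,
\begin{equation}\label{2.1}
\|u\|_{C^{1,\alpha_0}(B_R)}\le C_R\Big(\|u\|_{L^\infty(B_1)}+\|f\|_{L^q(B_1)}^{\frac1{p-1}}\Big).
\end{equation}
If $f=0$, then also, for $r<1$,
\begin{equation}\label{2.2}
\sup_{B_{r/2}}|Du|^2\le Cr^{-n}\int_{B_r}|Du|^2\,dx.
\end{equation}
\end{proposition}

To write the system in non-divergence form we need some notation. A \textit{Hessian} is an array $A=(A^\beta_{ij})$, with $1\le\beta\le N$ and $1\le i,j\le n$, that is symmetric in $i,j$. We denote by $A_i$ the $N\times n$ matrix $(A^\beta_{ij})_{\beta,j}$. Given an $N\times n$ matrix $\nu$ with $|\nu|=1$, put
$$
G:=\nu^{\mathsf T}\nu,\qquad g_A:=(A_i:\nu)_{i=1}^n\in\R^n,\qquad R_A:=\nu g_A\in\R^N .
$$
Then $0\le G\le I$ and $\operatorname{tr}G=1$. For two Hessians $A$ and $H$ define
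\begin{equation}\label{2.3}
S(A,H):=g_A\cdot g_H+\sum_{i,k}G_{ik}\,A_i:H_k-2R_A\cdot R_H .
\end{equation}
In the scalar case, $R_A=A\nu\cdot\nu$ and $S(A,A)=2(|A\nu|^2-R_A^2)$.

\begin{lemma}\label{l2.1}
The symmetric bilinear form $S$ is nonnegative, and
\begin{equation}\label{2.4}
|R_H|^2+S(H,H)\le|H|^2 .
\end{equation}
Moreover, for each Hessian $A$ there is a vector $z\in\R^N$, independent of $\nu$, such that
\begin{equation}\label{2.5}
|R_A-z|^2+\tfrac12S(A,A)\le K|A|^2,\qquad
K:=\begin{cases}1/2&\text{if }N=1,\\ 2/3&\text{if }N\ge2.\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
Let $H_i^\perp:=H_i-(g_H)_i\nu$. Since $|R_H|^2=Gg_H\cdot g_H$, we have
$$
S(H,H)=(I-G)g_H\cdot g_H+\sum_{i,k}G_{ik}\,H_i^\perp:H_k^\perp\ge0 .
$$
Hence $|R_H|^2+S(H,H)\le|g_H|^2+\sum_i|H_i^\perp|^2=|H|^2$, which is \eqref{2.4}.

For $N=1$, let $\lambda_\pm$ be the extreme eigenvalues of $A$ and $z=\frac12(\lambda_++\lambda_-)$. The left side of \eqref{2.5} equals
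$$
|(A-zI)\nu|^2\le\tfrac14(\lambda_+-\lambda_-)^2\le\tfrac12|A|^2 .
$$

For $N\ge2$, normalize $|A|=1$ and rotate $\R^n$ so that the Gram matrix $M=(A_i:A_k)$ is diagonal, with largest entry $\lambda=M_{11}$. Put $\mu=1-\lambda$ and $g=g_A=(g_1,g')$. Twice the left side of \eqref{2.5} is
$$
J:=|g|^2+G:M-4R_A\cdot z+2|z|^2 .
$$
The matrices $A_i$ are mutually orthogonal. By Bessel's inequality there are $s_1,s_2\ge0$ with
\begin{equation}\label{2.6}
|g_1|=\sqrt\lambda\,s_1,\qquad |g'|\le\sqrt{\min\{\lambda,\mu\}}\,s_2,\qquad s_1^2+s_2^2\le1 .
\end{equation}
If $\lambda\le\frac23$, the choice $z=0$ gives $J\le2\lambda\le\frac43$.

Suppose $\lambda>\frac23$. Let $a=(A^\beta_{11})_\beta\in\R^N$, take $z=a/4$, and define $t\ge0$ by
$$
t^2:=\lambda-|a|^2=\sum_{\beta}\sum_{j>1}(A^\beta_{1j})^2 .
$$
The symmetry of $A$ gives $t^2\le\mu$. Let $\nu_j\in\R^N$ be the columns of $\nu$ and $y:=(\sum_{j>1}|\nu_j|^2)^{1/2}$. Then $|g_1-a\cdot\nu_1|\le ty$, and therefore, by \eqref{2.6},
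$$
R_A\cdot a=\sum_jg_j\,\nu_j\cdot a\ge g_1^2-y\big(|g_1|t+|g'||a|\big)\ge g_1^2-y\sqrt{\lambda t^2+\mu|a|^2}.
$$
We also have $G:M\le\lambda-(\lambda-\mu)y^2$, $|g'|^2\le\mu$ and $\lambda t^2+\mu|a|^2=\lambda\mu+(\lambda-\mu)t^2$. Maximizing in $y$, we obtain
\begin{align*}
J&\le1-(\lambda-\mu)y^2+y\sqrt{\lambda\mu+(\lambda-\mu)t^2}+\frac{\lambda-t^2}8\\
&\le1+\frac{\lambda\mu}{4(\lambda-\mu)}+\frac{\lambda+t^2}8\le1+\frac16+\frac18<\frac43,
\end{align*}
where we used $\lambda\mu\le\frac29$ and $\lambda-\mu\ge\frac13$.
\end{proof}

For $v\in W^{2,2}_{\loc}$ we always take $\nu=Dv/|Dv|$ where $Dv\ne0$, and a fixed unit matrix elsewhere. We write $\mathcal R[v]:=R_{D^2v}$. By \eqref{2.4}, $|\mathcal R[v]|\le|D^2v|$. Recall that $D^2v=0$ almost everywhere on $\{Dv=0\}$.

The next lemma is the standard consequence of the Cordes condition (see \cite{MW88} for $N=1$).

\begin{lemma}\label{l2.2}
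Let $2<p<3$ and let $u$ be $p$-harmonic in $B_1$ with $|u|\le1$. Then $\|u\|_{W^{2,2}(B_{3/4})}\le C$, and
\begin{equation}\label{2.7}
\Delta u+\kappa\mathcal R[u]=0\quad\text{a.e. in }B_{3/4}.
\end{equation}
\end{lemma}

\begin{proof}
Let $u_\varepsilon$ minimize $\int_{B_{7/8}}(\varepsilon+|Dv|^2)^{p/2}dx$ with the boundary values of $u$, where $0<\varepsilon<1$. It is smooth in the interior, by \cite{Uh77} and Schauder theory. By \eqref{2.1}, minimality and strict convexity, $\|Du_\varepsilon\|_{L^p}\le C$ and $u_\varepsilon\rightharpoonup u$ in $W^{1,p}$ as $\varepsilon\to0$. The Euler--Lagrange system reads
$$
\Delta u_\varepsilon+\kappa\frac{|Du_\varepsilon|^2}{\varepsilon+|Du_\varepsilon|^2}\,\mathcal R[u_\varepsilon]=0,
$$
so $|\Delta u_\varepsilon|\le\kappa|D^2u_\varepsilon|$. For a cutoff function $\zeta$, integration by parts gives
\begin{align*}
(1-\kappa^2)\int\zeta^2|D^2u_\varepsilon|^2dx&\le\int\zeta^2\big(|D^2u_\varepsilon|^2-|\Delta u_\varepsilon|^2\big)dx\\
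&\le C\int|\zeta||D\zeta||Du_\varepsilon||D^2u_\varepsilon|\,dx .
\end{align*}
This yields a uniform $W^{2,2}$ bound on $B_{3/4}$, which passes to $u$. On the open set $\{Du\neq0\}$ we obtain \eqref{2.7} by expanding the divergence. On its complement both terms vanish almost everywhere.
\end{proof}

Finally, we recall the Hermite expansion (see \cite[Chapters 1 and 5]{B98}). Let $\gamma$ be the standard Gaussian measure on $\R^n$. From now on $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$, without subscript, refer to $L^2(\gamma)$. Let $v\in W^{2,2}(\R^n;\R^N)$ have compact support, and let $v_\ell$ be its orthogonal projection onto the span of the Hermite polynomials of degree $\ell$. The operator $Lv:=(x\cdot D)v-\Delta v$ satisfies
\begin{equation}\label{2.8}
\langle Lv,\varphi\rangle=\langle Dv,D\varphi\rangle\quad(\varphi\in W^{1,2}_{\loc}),\qquad Lv=\sum_\ell\ell\,v_\ell .
\end{equation}
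Moreover, $\partial_i(v_\ell)=(\partial_iv)_{\ell-1}$, and
\begin{equation}\label{2.9}
\|Dv\|^2=\sum_\ell\ell\|v_\ell\|^2,\qquad \|D^2v\|^2=\sum_\ell\ell(\ell-1)\|v_\ell\|^2 .
\end{equation}
In particular, $D^2v_2=\int D^2v\,d\gamma$ is constant and $|D^2v_2|^2=2\|v_2\|^2$.

\section{A monotonicity formula}\label{s3}

The first two results of this section hold for every compactly supported $v\in W^{2,2}(\R^n;\R^N)$. No equation is assumed.

\begin{lemma}\label{l3.1}
For every constant Hessian $A$,
\begin{equation}\label{3.1}
\langle R_A,Lv\rangle=\int S(A,D^2v)\,d\gamma .
\end{equation}
\end{lemma}

\begin{proof}
Put $\rho=|Dv|$ and $H=D^2v$. Apply \eqref{2.8} to
$$
\varphi^\beta=\frac{\rho^2}{\rho^2+\varepsilon}R_A^\beta=\frac{\sum_i\partial_iv^\beta\,(A_i:Dv)}{\rho^2+\varepsilon}.
$$
Since $\partial_k(\rho^2)=2\rho\,(g_H)_k$, we find
$$
Dv:D\varphi=\frac{\rho^2}{\rho^2+\varepsilon}\Big(g_A\cdot g_H+\sum_{i,k}G_{ik}\,A_i:H_k\Big)-\frac{2\rho^4}{(\rho^2+\varepsilon)^2}\,R_A\cdot R_H .
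$$
Let $\varepsilon\to0$. Dominated convergence gives \eqref{3.1} with both integrals restricted to $\{Dv\ne0\}$. On the complement, $H$ and $Lv$ vanish almost everywhere.
\end{proof}

Given real numbers $c=(c_\ell)_{\ell\ge1}$ with $|c_\ell|\le3\ell$, and $k\in[1,2]$, set
\begin{gather*}
Q_c(v):=\sum_{\ell\ge1}c_\ell\|v_\ell\|^2,\qquad \chi:=\sum_{\ell\ge1}c_\ell v_\ell,\\
\mathcal D_{c,k}(v):=\sum_{\ell\ge1}c_\ell(\ell-k)\|v_\ell\|^2-\kappa\langle\mathcal R[v],\chi\rangle .
\end{gather*}
We use the numerical parameters in the following table.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|c|c|c|c|}
\hline
 & $\Lambda$ & $\theta$ & $\eta$ & $\tau$ & $\Theta$\\ \hline
$N=1$ & $5/2$ & $1/2$ & $6/7$ & $6$ & $9/10$\\ \hline
$N\ge2$ & $3$ & $2/5$ & $9/10$ & $10$ & $3/4$\\ \hline
\end{tabular}
\end{center}
In both rows,
\begin{equation}\label{3.2}
2\eta\theta+\theta^2/\tau\le\Theta .
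\end{equation}
The next inequality is the core of the paper.

\begin{proposition}\label{p3.1}
Assume \eqref{cc} and choose
\begin{equation}\label{3.3}
c_1=-1,\qquad c_2=2,\qquad c_\ell=\Lambda\ell\quad(\ell\ge3).
\end{equation}
Then, for $\frac32\le k\le1+\alpha_*$,
$$
\mathcal D_{c,k}(v)\ge\frac{\kappa}{1000}\|Dv\|^2 .
$$
\end{proposition}

\begin{proof}
Put $H=D^2v$ and $A=D^2v_2$, and let $z$ be the vector that Lemma \ref{l2.1} associates with $A$. Both $\chi$ and $Lv$ are orthogonal to constants. By Lemma \ref{l3.1},
$$
\langle R_H,\chi\rangle=\int\big(\chi\cdot R_H+\theta S(A,H)\big)d\gamma-\theta\langle R_A-z,Lv\rangle .
$$
In the integral we write $H=\eta A+W$, keeping $\nu$ unchanged. The Cauchy--Schwarz inequality and \eqref{2.4} give, pointwise,
\begin{align*}
\chi\cdot R_W+\theta S(A,W)&\le\big(|\chi|^2+\theta^2S(A,A)\big)^{1/2}|W|\\
&\le\frac{|\chi|^2+\theta^2S(A,A)}{2\tau}+\frac\tau2|W|^2 .
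\end{align*}
We use first \eqref{3.2}, and then Young's inequality and \eqref{2.5}:
\begin{align*}
\langle R_H,\chi\rangle
&\le\langle R_A-z,\eta\chi-\theta Lv\rangle+\frac\Theta2\int S(A,A)\,d\gamma+\frac{\|\chi\|^2}{2\tau}+\frac\tau2\|W\|^2\\
&\le\Theta K|A|^2+\frac{\|\eta\chi-\theta Lv\|^2}{4\Theta}+\frac{\|\chi\|^2}{2\tau}+\frac\tau2\|W\|^2 .
\end{align*}
Now $|A|^2=2\|v_2\|^2$ and
$$
\|W\|^2=2(1-\eta)^2\|v_2\|^2+\sum_{\ell\ge3}\ell(\ell-1)\|v_\ell\|^2 .
$$
Hence $\langle\mathcal R[v],\chi\rangle\le\sum_{\ell\ge1}d_\ell\|v_\ell\|^2$, where
\begin{gather*}
d_1=\frac{(\eta+\theta)^2}{4\Theta}+\frac1{2\tau},\qquad
d_2=2K\Theta+\frac{(\eta-\theta)^2}{\Theta}+\frac2\tau+\tau(1-\eta)^2,\\
d_\ell=\omega\ell^2+\frac\tau2\ell(\ell-1)\quad(\ell\ge3),\qquad
\omega:=\frac{(\eta\Lambda-\theta)^2}{4\Theta}+\frac{\Lambda^2}{2\tau}.
\end{gather*}
By \eqref{2.9}, it remains to check that
$$
e_\ell:=\frac{c_\ell(\ell-k)}\kappa-d_\ell\ge\frac\ell{1000}\qquad\text{for all }\ell\ge1 .
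$$
Since $\frac32\le k\le2-\sigma\kappa$, we have
$$
e_1\ge\frac1{2\kappa}-d_1,\qquad e_2\ge2\sigma-d_2,
$$
and, for $\ell\ge3$,
$$
\frac{e_\ell}\ell\ge\Lambda\Big(\frac{\ell-2}\kappa+\sigma\Big)-\omega\ell-\frac\tau2(\ell-1).
$$

\textbf{Case 1.} Let $N=1$, so that $\kappa\le\frac3{10}$, $\sigma=\frac34$ and $K=\frac12$. Then $d_1<0.6$, $\omega<1.28$ and
$$
d_2=\frac9{10}+\frac{125}{882}+\frac13+\frac6{49}<1.498 .
$$
Thus $e_1>1$, $e_2>0.002$, and $e_\ell/\ell\ge4.05\,\ell-11.8\ge0.35$ for $\ell\ge3$.

\textbf{Case 2.} Let $N\ge2$, so that $\kappa\le\frac15$, $\sigma=0.82$ and $K=\frac23$. Then $d_1<0.62$, $\omega<2.22$ and
$$
d_2=1+\frac13+\frac15+\frac1{10}<1.634 .
$$
Thus $e_1>1$, $e_2>0.006$, and $e_\ell/\ell\ge7.78\,\ell-22.54\ge0.8$ for $\ell\ge3$.
\end{proof}

We now bring in the equation. Fix $\zeta\in C_c^\infty(B_{3/4})$ with $\zeta=1$ in $B_{1/2}$. For $u$ defined in $B_1$ put
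$$
w:=\zeta u,\qquad v^r(x):=w(rx).
$$

\begin{lemma}\label{l3.2}
Let $2<p<3$ and let $u$ be $p$-harmonic in $B_1$ with $|u|\le1$. If $|c_\ell|\le3\ell$ and $1\le k\le2$, then
\begin{equation}\label{3.4}
\frac d{dr}\Big(r^{-2k}Q_c(v^r)\Big)\ge2r^{-2k-1}\mathcal D_{c,k}(v^r)-Cr^{4-2k},\qquad 0<r\le1 .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{l2.2}, $\|w\|_{W^{2,2}(\R^n)}\le C$. The map $F:=\Delta w+\kappa\mathcal R[w]$ satisfies $\|F\|_{L^2(\R^n)}\le C$ and vanishes in $B_{1/2}$. The curve $r\mapsto v^r$ is $C^1$ with values in $W^{1,2}(\R^n)$, and
$$
r\partial_rv^r=(x\cdot D)v^r=Lv^r+\Delta v^r=Lv^r-\kappa\mathcal R[v^r]+r^2F(r\,\cdot).
$$
By \eqref{2.9}, $|Q_c(v)|\le3\|Dv\|^2$. We may therefore differentiate, and we get
$$
\frac r2\frac d{dr}Q_c(v^r)-kQ_c(v^r)=\mathcal D_{c,k}(v^r)+r^2\langle F(r\,\cdot),\chi\rangle,
$$
where $\chi$ is formed from $v^r$. Here $\|\chi\|\le3(\|Dv^r\|+\|D^2v^r\|)\le Cr^{-n/2}$. Since $F(r\,\cdot)$ vanishes in $B_{1/(2r)}$, we also have $\|F(r\,\cdot)\|\le Cr^{-n/2}e^{-1/(16r^2)}$. The last term in the identity is thus at most $Cr^5$ in absolute value, and \eqref{3.4} follows.
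\end{proof}

\section{Sharp regularity estimates}\label{s4}

We can now state the main result.

\begin{theorem}\label{t4.1}
Let $n\ge2$, $N\ge1$ and $n<q\le\infty$, and assume \eqref{cc}. Let $u$ be a bounded weak solution of \eqref{1.1} in $B_1$ with $f\in L^q(B_1;\R^N)$. Then, with $\alpha$ given by \eqref{1.4},
\begin{equation}\label{4.1}
\|u\|_{C^{1,\alpha}(B_{1/2})}\le C\Big(\|u\|_{L^\infty(B_1)}+\|f\|_{L^q(B_1)}^{\frac1{p-1}}\Big).
\end{equation}
In particular, $u\in C^{1,\frac1{p-1}}_{\loc}(B_1)$ when $f$ is bounded. If $f=0$, then \eqref{4.1} holds for every $\alpha\in(0,\alpha_*)$. The constant $C$ depends only on $n$, $N$, $p$, $q$ and $\alpha$.
\end{theorem}

\begin{remark}
The exponent \eqref{1.4} cannot be raised. The function $|x|^{1+\beta}$, multiplied by a fixed unit vector if $N\ge2$, solves \eqref{1.1} with $|f|$ a multiple of $|x|^{\beta(p-1)-1}$. This source lies in $L^q(B_1)$ for every $\beta>\alpha$.
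\end{remark}

In the rest of the section we assume \eqref{cc}. Either $\alpha$ is given by \eqref{1.4}, or $f=0$ and $\alpha\in(0,\alpha_*)$ is arbitrary. In both cases $\alpha<\alpha_*$.

\subsection{Estimates in the critical zone}

We begin with $p$-harmonic maps at a point where the gradient vanishes.

\begin{proposition}\label{p4.1}
Let $u$ be $p$-harmonic in $B_1$, with $|u|\le1$ and $Du(0)=0$. Then
$$
\sup_{B_r}|u-u(0)|\le C_*r^{1+\alpha_*},\qquad 0<r\le\tfrac18,
$$
where $C_*$ depends only on $n$, $N$ and $p$.
\end{proposition}

\begin{proof}
The form $Q_c$ given by \eqref{3.3} is indefinite. The first two steps show that it is almost nonnegative along $v^r$.

\textbf{Step 1.} Take $\tilde c_1=0$, $\tilde c_\ell=\ell$ for $\ell\ge2$, and $k=1.55$. For $\ell\ge2$ one has $\ell-k\ge(2-k)(\ell-1)$ and $\ell^2\le2\ell(\ell-1)$. By \eqref{2.9} and $|\mathcal R[v]|\le|D^2v|$,
$$
\mathcal D_{\tilde c,k}(v)\ge(0.45-\sqrt2\,\kappa)\|D^2v\|^2\ge0 .
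$$
Integrating \eqref{3.4} over $(r,1)$ gives $Q_{\tilde c}(v^r)\le Cr^{3.1}$. With $m(r):=\int Dw(rx)\,d\gamma(x)$, this means
\begin{equation}\label{4.2}
\|Dw(r\,\cdot)-m(r)\|\le Cr^{0.55}.
\end{equation}
The Gaussian density is bounded below on $B_1$, so the mean of $|Dw-m(r)|$ over $B_r$ is at most $Cr^{0.55}$. Hence $|m(r)-m(r/2)|\le Cr^{0.55}$. Since $Dw$ is bounded and continuous, $m(r)\to Du(0)=0$ as $r\to0$. Summing over dyadic radii we get $|m(r)|\le Cr^{0.55}$, and by \eqref{4.2},
\begin{equation}\label{4.3}
\|Dv^r\|^2\le Cr^{3.1}.
\end{equation}

\textbf{Step 2.} Take $c$ as in \eqref{3.3} and $k=\frac32$. By \eqref{4.3}, $r^{-3}Q_c(v^r)\to0$ as $r\to0$. We integrate \eqref{3.4} over $(0,r)$ and use Proposition \ref{p3.1} to obtain
\begin{equation}\label{4.4}
Q_c(v^r)\ge-Cr^5 .
\end{equation}

\textbf{Step 3.} Keep the same $c$ and take $k=1+\alpha_*$. By Proposition \ref{p3.1}, \eqref{3.4} and \eqref{4.4},
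$$
\frac\kappa{500}\int_r^1s^{-2k-1}\|Dv^s\|^2\,ds\le Q_c(v^1)-r^{-2k}Q_c(v^r)+C\le C .
$$
For $r\le\frac14$ and $r\le s\le2r$ we have $r^{2-n}\int_{B_r}|Du|^2dx\le C\|Dv^s\|^2$. It follows that
$$
r^{-n}\int_{B_r}|Du|^2\,dx\le Cr^{2\alpha_*},
$$
and \eqref{2.2} completes the proof.
\end{proof}

Compactness extends this estimate, for one scale, to small gradients and small sources.

\begin{lemma}\label{l4.1}
There are $\lambda\in(0,\frac18]$ and $\delta\in(0,1)$ with the following property. If $u$ is a weak solution of \eqref{1.1} in $B_1$ with $|u|\le1$, $\|f\|_{L^q(B_1)}\le\delta$ and $|Du(0)|\le\delta$, then
$$
\sup_{B_\lambda}|u-u(0)|\le\lambda^{1+\alpha}.
$$
\end{lemma}

\begin{proof}
Choose $\lambda$ so that $C_*\lambda^{\alpha_*-\alpha}\le\frac12$. Suppose the claim fails for a sequence of solutions $u_j$ with $\delta=1/j$. By \eqref{2.1}, a subsequence converges in $C^1_{\loc}(B_1)$. The limit $h$ is $p$-harmonic, with $|h|\le1$, $Dh(0)=0$ and $\sup_{B_\lambda}|h-h(0)|\ge\lambda^{1+\alpha}$. This contradicts Proposition \ref{p4.1}.
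\end{proof}

We turn to the proof of Theorem \ref{t4.1}. After multiplying $u$ by a constant, we may assume that $|u|\le\frac12$ and $\|f\|_{L^q(B_1)}\le\delta$. It suffices to show that
\begin{equation}\label{4.5}
|Du(x)-Du(0)|\le C|x|^\alpha\qquad\text{for }|x|\le\tfrac12 .
\end{equation}
Indeed, \eqref{4.1} follows from \eqref{2.1} and from \eqref{4.5}, rescaled to the balls $B_{1/2}(x_0)$ with $x_0\in B_{1/2}$.

For $0<r\le1$, the map
$$
u_r(x):=\frac{u(rx)-u(0)}{r^{1+\alpha}}
$$
solves \eqref{1.1} in $B_1$ with source $f_r(x)=r^{1-\alpha(p-1)}f(rx)$. The choice of $\alpha$ gives $\|f_r\|_{L^q(B_1)}\le\delta$. Set
$$
\varrho:=\min\big\{1,(|Du(0)|/\delta)^{1/\alpha}\big\}.
$$
If $r>\varrho$, then $|Du_r(0)|\le\delta$: at these scales the origin lies in the critical zone. Since $|u_1|\le1$, Lemma \ref{l4.1} and induction give $|u_{\lambda^j}|\le1$ in $B_1$ whenever $\lambda^j\ge\varrho$. Consequently,
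\begin{equation}\label{4.6}
\sup_{B_1}|u_r|\le\lambda^{-1-\alpha}\qquad\text{for all }r\in(0,1]\text{ with }r\ge\varrho .
\end{equation}
Applying \eqref{2.1} to $u_r$, we find for the same radii
\begin{equation}\label{4.7}
\sup_{B_{r/2}}|Du|\le Cr^\alpha .
\end{equation}
If $Du(0)=0$, this proves \eqref{4.5}.

\subsection{Estimates outside of the critical zone}

Assume now that $\varrho>0$, and let $U:=u_\varrho$. Then $|DU(0)|\ge\delta$, and $\|U\|_{C^{1,\alpha_0}(B_{1/2})}\le C$ by \eqref{4.6} and \eqref{2.1}. Hence there is $s\in(0,\frac16)$, with the same dependence as $C$, such that $|DU-DU(0)|\le\delta/2$ in $B_{3s}$.

Write $\mathcal A(\xi)=|\xi|^{p-2}\xi$. For $0<h<s$, the difference quotient $U^h$ of $U$ in a coordinate direction $e_i$ solves, in $B_{2s}$, the linear system
$$
-\Div(\mathbf A^hDU^h)=\partial_i\int_0^1f_\varrho(\cdot+the_i)\,dt,
$$
where
$$
\mathbf A^h(x)=\int_0^1\mathcal A'\big((1-t)DU(x)+tDU(x+he_i)\big)\,dt .
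$$
The arguments of $\mathcal A'$ are bounded and have norm at least $\delta/2$. The coefficients $\mathbf A^h$ are therefore positive definite and H\"older continuous, with uniform bounds.

Let $m:=n/(1-\alpha)$. Either $f=0$, or \eqref{1.4} gives $m\le q$. The interior $W^{1,m}$ estimate for linear systems \cite[Chapter 7]{GM} yields $\|DU^h\|_{L^m(B_s)}\le C$. Thus $\|U\|_{W^{2,m}(B_s)}\le C$, and Morrey's inequality gives $[DU]_{C^{0,\alpha}(B_s)}\le C$.

Scaling back, we obtain \eqref{4.5} for $|x|<s\varrho$. For $s\varrho\le|x|\le\frac12$, it follows from \eqref{4.7} with $r=\max\{\varrho,2|x|\}$. Theorem \ref{t4.1} is proved.

\medskip

The first consequence concerns the evolution equation. Let $Q_r:=B_r\times(-r^2,0]$.

\begin{corollary}\label{c4.1}
Let $n\ge2$ and $2<p\le\frac{23}{10}$. Let $u$ be a bounded, continuous, scalar weak solution of \eqref{1.2} in $Q_1$. Then
$$
|Du(x,t)-Du(y,s)|\le C\Big(|x-y|^{\frac1{p-1}}+|t-s|^{\frac1p}\Big)\qquad\text{in }Q_{1/8},
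$$
where $C$ depends only on $n$, $p$ and $\|u\|_{L^\infty(Q_1)}$. The exponent $\frac1{p-1}$ is optimal.
\end{corollary}

\begin{proof}
We follow the reduction in \cite{LLYZ}. By \cite[Theorem 1.1]{LLYZ}, which holds for all $p>2$ and applies to continuous weak solutions, $\|u_t\|_{L^\infty(Q_{1/2})}\le C$. So for almost every $t\in(-\frac14,0)$, the function $u(\cdot,t)$ solves \eqref{1.1} in $B_{1/2}$ with a source bounded by $C$. Theorem \ref{t4.1} bounds its $C^{1,\frac1{p-1}}(B_{1/4})$ norm, and by continuity the bound holds for every $t\in(-\frac14,0]$.

Taylor's formula applied to $u(\cdot,t)-u(\cdot,s)$ now gives, for $x\in B_{1/8}$ and $0<r\le\frac18$,
$$
|Du(x,t)-Du(x,s)|\le C\Big(r^{\frac1{p-1}}+\frac{|t-s|}r\Big).
$$
Choose $r=|t-s|^{1/p'}/8$. Optimality is shown by the solution $|x|^{p'}+n(p')^{p-1}t$.
\end{proof}

The second consequence is a Liouville theorem.

\begin{corollary}\label{c4.2}
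Assume \eqref{cc}. Let $u:\R^n\to\R^N$ be $p$-harmonic, with $|u(x)|\le C(1+|x|)^{1+\beta}$ for some $\beta\in[0,\alpha_*)$. Then $u$ is affine. In particular, this holds if $u$ grows at most like $|x|^{p'}$.
\end{corollary}

\begin{proof}
Fix $\alpha\in(\beta,\alpha_*)$. Theorem \ref{t4.1}, rescaled to $B_{2R}$, gives $[Du]_{C^{0,\alpha}(B_R)}\le CR^{\beta-\alpha}$ for $R\ge1$. Let $R\to\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ASRT} M.D. Amaral, J.V. da Silva, G.C. Ricarte, R. Teymurazyan, \textit{Sharp regularity estimates for quasilinear evolution equations}, Israel J. Math. 231 (2019), 25--45.

\bibitem{ATU17} D.J. Ara\'ujo, E.V. Teixeira, J.M. Urbano, \textit{A proof of the $C^{p'}$-regularity conjecture in the plane}, Adv. Math. 316 (2017), 541--553.

\bibitem{ATU18} D.J. Ara\'ujo, E.V. Teixeira, J.M. Urbano, \textit{Towards the $C^{p'}$-regularity conjecture in higher dimensions}, Int. Math. Res. Not. 2018 (2018), 6481--6495.

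\bibitem{AZ} D.J. Ara\'ujo, L. Zhang, \textit{Optimal $C^{1,\alpha}$ estimates for a class of elliptic quasilinear equations}, Commun. Contemp. Math. 22 (2020), 1950014.

\bibitem{BDW} A.Kh. Balci, L. Diening, M. Weimar, \textit{Higher order Calder\'on--Zygmund estimates for the $p$-Laplace equation}, J. Differential Equations 268 (2020), 590--635.

\bibitem{B98} V.I. Bogachev, \textit{Gaussian measures}, Mathematical Surveys and Monographs 62, American Mathematical Society, Providence, RI, 1998.

\bibitem{C56} H.O. Cordes, \textit{\"Uber die erste Randwertaufgabe bei quasilinearen Differentialgleichungen zweiter Ordnung in mehr als zwei Variablen}, Math. Ann. 131 (1956), 278--312.

\bibitem{D83} E. DiBenedetto, \textit{$C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations}, Nonlinear Anal. 7 (1983), 827--850.

\bibitem{DF85} E. DiBenedetto, A. Friedman, \textit{H\"older estimates for nonlinear degenerate parabolic systems}, J. Reine Angew. Math. 357 (1985), 1--22.

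\bibitem{DKS} L. Diening, P. Kaplick\'y, S. Schwarzacher, \textit{BMO estimates for the $p$-Laplacian}, Nonlinear Anal. 75 (2012), 637--650.

\bibitem{GM} M. Giaquinta, L. Martinazzi, \textit{An introduction to the regularity theory for elliptic systems, harmonic maps and minimal graphs}, 2nd ed., Edizioni della Normale, Pisa, 2012.

\bibitem{IM89} T. Iwaniec, J.J. Manfredi, \textit{Regularity of $p$-harmonic functions on the plane}, Rev. Mat. Iberoamericana 5 (1989), 1--19.

\bibitem{LL} S.-C. Lee, T. Lee, \textit{The $C^{p'}$-regularity conjecture near $p=2$}, arXiv:2609.09966.

\bibitem{LLYZ} S.-C. Lee, Y. Lian, H. Yun, K. Zhang, \textit{Time derivative estimates for parabolic $p$-Laplace equations and applications to optimal regularity}, arXiv:2503.04384.

\bibitem{MWZ1} D. Ma, P. Wang, H. Zhu, \textit{The $C^{p'}$-regularity conjecture at large exponents}, arXiv:2612.05326.

\bibitem{MWZ2} D. Ma, P. Wang, H. Zhu, \textit{The $C^{p'}$-regularity conjecture and the strict H\"older exponent gap}, arXiv:2612.14421.

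\bibitem{MW88} J.J. Manfredi, A. Weitsman, \textit{On the Fatou theorem for $p$-harmonic functions}, Comm. Partial Differential Equations 13 (1988), 651--668.

\bibitem{Oh1} J. Oh, \textit{Sharp regularity of $p$-harmonic functions near $p=2$}, arXiv:2612.13058.

\bibitem{Oh2} J. Oh, \textit{Optimal gradient regularity and the $C^{p'}$-regularity conjecture under axial symmetry}, arXiv:2612.09332.

\bibitem{T84} P. Tolksdorf, \textit{Regularity for a more general class of quasilinear elliptic equations}, J. Differential Equations 51 (1984), 126--150.

\bibitem{Uh77} K. Uhlenbeck, \textit{Regularity for a class of non-linear elliptic systems}, Acta Math. 138 (1977), 219--240.

\bibitem{Ur68} N.N. Ural'tseva, \textit{Degenerate quasilinear elliptic systems}, Zap. Nauchn. Sem. LOMI 7 (1968), 184--222.

\end{thebibliography}

\end{document}
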